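\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\p}{\partial}
\newcommand{\va}{\varphi}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Nonlinear Thin Obstacles and Two-Phase Branch Points]{The Structure of the Free Boundary for Nonlinear Thin Obstacle Problems and of the Branch Set in the Two-Phase Bernoulli Problem}
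\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the (interior) thin obstacle problem for quasilinear elliptic equations with real analytic data, in every dimension and without symmetry assumptions. We prove that solutions have a finite order of contact at every free boundary point, and that the whole free boundary is rectifiable and has locally finite Minkowski content in codimension two. The same conclusion is obtained for the branch set of minimizers of the two-phase Bernoulli functional. The main new tool is a nonlinear analogue of Pringsheim's theorem, which turns the sign of the contact pressure into a unique continuation principle.
\end{abstract}

\subjclass[2020]{Primary 35R35; Secondary 35B60, 35J87}
\keywords{Thin obstacle problem, two-phase Bernoulli problem, branch points, unique continuation, rectifiability}

\maketitle

\section{Introduction}

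\subsection{Problem and Setting}
In this article we determine the size and the structure of the \emph{whole} free boundary in the interior thin obstacle problem for nonlinear equations with analytic data. As a second application of the method, we bound the set of branch points in the two-phase Bernoulli problem.

Let $\Omega\subset\R^{n+1}$, $n\geq1$, be open, and let $\M$ be a connected, real analytic hypersurface which separates $\Omega$ into open sets $\Omega_\pm$. Let $\phi:\M\to\R$ be real analytic. We consider Lipschitz functions $w$ with $w\geq\phi$ on $\M$ and
\begin{align}\label{eq:vi}
\int_\Omega a(x,w,\nabla w)\cdot\nabla(v-w)+a_0(x,w,\nabla w)(v-w)\,dx\geq0
\end{align}
for all Lipschitz functions $v$ such that $v\geq\phi$ on $\M$ and $v-w$ has compact support. We assume that
\begin{itemize}
\item the functions $a(x,z,p)$ and $a_0(x,z,p)$ are real analytic,
\item $D_pa(x,z,p)\xi\cdot\xi>0$ for $\xi\neq0$.
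\end{itemize}
Neither the matrix $D_pa$ nor the solution is required to be symmetric. The choice $a=p/\sqrt{1+|p|^2}$, $a_0=0$ is Nitsche's problem of a minimal graph above a thin obstacle \cite{Ni69}.

By \cite[Theorem A]{Sp} we have $w\in C^{1,\beta}_{loc}(\Omega_\pm\cup\M)$ for every $\beta<1/2$; we only use this for some $\beta>0$. Hence the \emph{gap} $f:=w|_{\M}-\phi$ and the \emph{contact pressure} $\sigma$, which is the sum of the two outer conormal derivatives of $w$ on $\M$, are H\"older continuous. They satisfy
\begin{align*}
f\geq0,\qquad\sigma\geq0,\qquad f\sigma=0.
\end{align*}
The \emph{free boundary} $\Gamma_w$ is the boundary of $\{f>0\}$ in $\M$. It is contained in the closed set $Z:=\{f=\sigma=0\}$.

Our second problem concerns local minimizers of the functional of Alt, Caffarelli and Friedman \cite{ACF84},
\begin{align}\label{eq:acf}
\int_\Omega|\nabla w|^2dx+\lambda_+^2|\{w>0\}|+\lambda_-^2|\{w<0\}|,\qquad\lambda_\pm>0.
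\end{align}
A point of $\p\{w>0\}\cap\p\{w<0\}\cap\Omega$ is a \emph{two-phase point}. It is a \emph{branch point} if $\{w=0\}$ has positive measure in each of its neighborhoods. At such a point the two free boundaries separate.

\subsection{Main results and ideas}
We say that a set has \emph{locally finite $(n-1)$-dimensional Minkowski content} if for each of its compact subsets there is a constant $C$ such that, for all $r\in(0,1)$, this subset can be covered by $Cr^{1-n}$ balls of radius $r$. Such a set has locally finite $\mathcal H^{n-1}$ measure, and it is locally finite if $n=1$.

\begin{thm}\label{thm:1}
Let $w$ be a solution to \eqref{eq:vi}. Then either $f\equiv\sigma\equiv0$ on $\M$, or the following hold.
\begin{itemize}
\item[(i)] There is no point at which $f+\sigma$ vanishes to infinite order.
\item[(ii)] The set $Z$, and hence the free boundary $\Gamma_w$, is countably $(n-1)$-rectifiable and has locally finite $(n-1)$-dimensional Minkowski content.
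\end{itemize}
\end{thm}

The dimension $n-1$ is attained at regular points. Analyticity cannot be replaced by smoothness. Indeed, if $\M$ is the graph of a smooth function $h\geq0$ and $\phi=0$, then the harmonic function $w=x_{n+1}$ is a solution whose contact set $\{h=0\}$ can be any closed set.

\begin{thm}\label{thm:2}
Let $w$ be a local minimizer of \eqref{eq:acf} in $\Omega\subset\R^{n+1}$, with arbitrary $\lambda_\pm>0$. Then the set of its branch points is countably $(n-1)$-rectifiable and has locally finite $(n-1)$-dimensional Minkowski content.
\end{thm}

In both theorems the constants in the covering estimate depend on the solution.

Let us describe the difficulty. For the Laplacian and a flat manifold $\M$ one discards the odd part of $w$, and the even part has a monotone frequency. In general the two parts are coupled. Where $f+\sigma$ is very small, $w$ is an analytic function plus a tiny remainder. This analytic function is not determined by the data, since its normal derivative on $\M$ is free. At a point of infinite order it is only a formal power series, so there is no exact solution which one could subtract.

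We use the sign of $\sigma$ instead. Suppose that $f$ is the sum of an analytic function and the restriction to $\R^n$ of the Newton potential of $\sigma$, and that $\sigma$ is flat at $0$. Up to the analytic contribution, $\Delta^kf(0)$ is then a positive multiple of the moment $\int\sigma(z)|z|^{1-n-2k}dz$. If $f$ is flat as well, these moments grow at most exponentially, and so $\sigma$ vanishes near $0$. This is the mechanism of Pringsheim's theorem on power series with nonnegative coefficients. We extend it to nonlinear problems in three steps.
\begin{itemize}
\item We show that the positivity persists for analytic linear systems close to the Laplacian, uniformly in $k$ (cf.\ Lemma \ref{lem:pos}).
\item We switch the pressure on from the outside inwards. The nonlinear terms contribute a relative error $be^{\eta k}$, where $b$ is the size of $\sigma$. It is essential that $\eta$ can be made arbitrarily small (cf.\ Corollary \ref{cor:taylor}).
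\item As a result, a bound $e^{-K}$ can be improved to $e^{-\Lambda K}$, for any $\Lambda$, on a ball which is smaller by a factor \emph{independent} of $\Lambda$ (cf.\ Proposition \ref{prop:prop}). A barrier argument then excludes infinite order.
\end{itemize}
At points of finite order we approximate $(f,\sigma)$, scale by scale, by the Cauchy data of solutions to the constant coefficient problem. Here we rely on the Schauder estimate of R\"uland and Shi \cite{RS17}. The resulting almost monotone frequency is fed into the covering scheme of Naber and Valtorta \cite{NV17}.

\subsection{Background}
Lewy \cite{Le72} showed that for the Laplacian in the plane and an analytic obstacle the contact set consists of finitely many intervals. In higher dimensions the optimal regularity and the theory of regular points are due to Athanasopoulos, Caffarelli and Salsa \cite{AC04,ACS08}. Focardi and Spadaro proved rectifiability and the Minkowski bound for the whole free boundary, for the Laplacian and a flat manifold \cite{FS18,FS22}. They also treated minimal graphs with a flat, zero obstacle and even data \cite{FS20}. The \emph{boundary} obstacle problem with Lipschitz coefficients and zero obstacle is covered by \cite{AFS24}. In all of these works there is no odd part, or it decouples.

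For the interior problem without symmetry, optimal regularity and the regularity of the regular free boundary were obtained by Koch, R\"uland and Shi \cite{KRS17} for Sobolev coefficients, by R\"uland and Shi \cite{RS17} for H\"older coefficients, and by Spadaro \cite{Sp} for quasilinear variational problems. These results concern the points of lowest order. To our knowledge, for nonlinear equations without symmetry it was not known that the whole free boundary is $\mathcal H^n$-negligible.

For \eqref{eq:acf}, De Philippis, Spolaor and Velichkov \cite{DSV21} proved that near two-phase points both free boundaries are $C^{1,\beta}$ graphs, which left the size of the branch set open. In the plane it can be studied by conformal methods \cite{DSV}, so the point of Theorem \ref{thm:2} is the case $n\geq2$. There the closest result is by Ferreri, Spolaor and Velichkov \cite{FSV24}. They bounded the dimension of the branch set of the one-phase problem at an analytic fixed boundary, which includes the \emph{symmetric} two-phase problem.

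Several of our tools are borrowed. A sign condition is used for unique continuation of harmonic functions in \cite{BR93}, and testing against a positive kernel gives the frequency gaps in \cite{FrS24}. Lemma \ref{lem:deform} combines complex scaling \cite{SZ91} with the parameter trick of \cite{An90}. The last part of the proof follows \cite{NV17,DMSV18,FS18}.

\subsection{Outline}
In Section \ref{sec:normal} we reduce both theorems to one local statement about systems. Section \ref{sec:analytic} contains the analytic estimates. In Section \ref{sec:finite}, which is the core of the article, we prove that the order of contact is finite. Section \ref{sec:structure} deals with the structure of the free boundary. The covering argument is given in the Appendix.

\section{A Normal Form}\label{sec:normal}
In this section we rewrite both problems as systems on a half-ball. We write $x=(x',y)\in\R^n\times\R$, $B_r^+=B_r\cap\{y>0\}$ and $B_r'=B_r\cap\{y=0\}$. H\"older norms are taken up to the boundary, and $\alpha\in(0,1/5]$ is small and fixed.

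\begin{defi}
Let $m\geq1$ and $\mathsf D\subset\{2,\dots,m\}$. A map $B_R^+\to\R^m$ is \emph{admissible} if its components with index in $\mathsf D$ vanish on $B_R'$. For $G=(G_1,G_0)$ we set
\begin{align*}
\langle G[u],\va\rangle:=\int_{B_R^+}G_1(x,u,\nabla u):\nabla\va+G_0(x,u,\nabla u)\cdot\va\,dx.
\end{align*}
An admissible map $u$ \emph{solves the system $G$ with source $\sigma$} if
\begin{align}\label{eq:sys}
\int_{B_R^+}\nabla u:\nabla\va\,dx+\langle G[u],\va\rangle=\int_{B_R'}\sigma\va^1dx'
\end{align}
for all admissible Lipschitz maps $\va$ which vanish near $\p B_R$. The solution is in \emph{normal form} if
\begin{equation}\label{N}\tag{N}
\begin{split}
&G\text{ is real analytic near }0,\quad G_1(0,0,0)=0,\quad D_pG_1(0,0,0)=0,\\
&u\in C^{1,2\alpha}(B_R^+),\quad u(0)=0,\quad\nabla u(0)=0,\\
&f:=u^1|_{B_R'}\geq0,\quad\sigma\geq0,\quad f\sigma=0.
\end{split}
\end{equation}
\end{defi}

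A pair $(f,\sigma)$ of functions on a ball in $\R^n$ has \emph{property} (P) if the following holds. For each $x\in Z=\{f=\sigma=0\}$ there are $T_x\in GL(n)$, $c_x>0$ and a solution $u_x$ in normal form with gap and source
\begin{align*}
f_x=f(x+T_x\,\cdot),\qquad\sigma_x=c_x\,\sigma(x+T_x\,\cdot).
\end{align*}
Moreover, $T_x$ and $c_x$ are $C^{0,\alpha}$ in $x$. The radius $R$, the norm of $u_x$, and the complex domain and bound of the corresponding nonlinearity are locally uniform in $x$.

\begin{lem}\label{lem:normal}
\begin{itemize}
\item[(i)] In suitable local coordinates, the gap and the pressure of a solution to \eqref{eq:vi} have property (P).
\item[(ii)] Near a two-phase point of a minimizer of \eqref{eq:acf}, the branch set is the image of $\p\{f>0\}$ under a $C^1$ embedding, for a pair $(f,\sigma)$ with property (P).
\end{itemize}
\end{lem}

\begin{proof}
(i) We change variables analytically and subtract an analytic extension of $\phi$, so that $\M=\{y=0\}$ and $\phi=0$. This multiplies $\sigma$ by a positive function. Let $x\in Z$. Then $\nabla'w(x)=0$. The two one-sided values of $\p_yw(x)$ agree, since $\sigma(x)=0$ and $a^{n+1}$ is strictly increasing in $p_{n+1}$. We subtract from $w$ the multiple of $y$ with this slope. From $a$ we subtract its value at the point and the antisymmetric part of its linearization there; this does not change the weak formulation.

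Write the symmetric part as $LL^T$, with $L$ upper triangular and with positive diagonal. Then $L$ preserves $\{y=0\}$ and its two sides, and in the coordinates $x+L\xi$ the linearization is a multiple of the identity. Let $u^1$ and $u^2$ be the even and the odd part of $w$ in these coordinates. Splitting the test functions in the same way gives \eqref{eq:sys} and \eqref{N}, with $\mathsf D=\{2\}$ and $T_x=L|_{\R^n}$.

(ii) By \cite{DSV21}, after a rotation, the boundaries of $\{\pm w>0\}$ are locally ordered $C^{1,\beta}$ graphs. The functions $w^\pm=\max\{\pm w,0\}$ are $C^{1,\beta}$ up to them. We have $|\nabla w^\pm|=\lambda_\pm$ at one-phase points, and $|\nabla w^+|^2-\lambda_+^2=|\nabla w^-|^2-\lambda_-^2\geq0$ at two-phase points. Define the hodograph transforms $v^\pm$ on $\{\pm y\geq0\}$ by $w(x',v^\pm(x',y))=\lambda_\pm y$, and let $a=D_p\big((1+|p'|^2)/p_{n+1}+p_{n+1}\big)$. Then $D_pa$ is symmetric and positive definite for $p_{n+1}>0$. Moreover, $\operatorname{div}a(\nabla v^\pm)=0$ and $a^{n+1}(\nabla v^\pm)=1-|\nabla w^\pm|^2/\lambda_\pm^2$. On $\{y=0\}$ we put
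\begin{align*}
f:=v^+-v^-,\qquad\sigma:=-\lambda_+^2a^{n+1}(\nabla v^+)=-\lambda_-^2a^{n+1}(\nabla v^-).
\end{align*}
Then $f,\sigma\geq0$ and $f\sigma=0$, the branch points correspond to $\p\{f>0\}$, and
\begin{align*}
\sum_\pm\lambda_\pm^2\int_{\{\pm y>0\}}a(\nabla v^\pm)\cdot\nabla\va^\pm dx=\int_{\{y=0\}}\sigma(\va^+-\va^-)\,dx'.
\end{align*}
At $x\in Z$ the gradients of $v^\pm$ agree, and $a(\nabla v^\pm(x))$ is tangential. We subtract this vector from $a$ and the common tangent plane from $v^\pm$, and change coordinates by $L$ as in (i). Then we reflect $v^-$ to the upper half-space and set
\begin{align*}
u^1=v^+-v^-,\qquad u^2=(\lambda_+^2v^++\lambda_-^2v^-)/(\lambda_+\lambda_-).
\end{align*}
The form $\sum_\pm\lambda_\pm^2|\nabla v^\pm|^2$ is a constant multiple of $|\nabla u|^2$. Thus the same substitution in the test functions gives \eqref{eq:sys} and \eqref{N} with $\mathsf D=\emptyset$.
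\end{proof}

\begin{thm}\label{thm:3}
Let $(f,\sigma)$ have property (P) and let $0\in Z$. Then one of the following holds.
\begin{itemize}
\item[(a)] $f=\sigma=0$ near $0$.
\item[(b)] $f+\sigma$ does not vanish to infinite order at $0$. In a neighborhood of $0$ the set $Z$ is countably $(n-1)$-rectifiable and has finite $(n-1)$-dimensional Minkowski content.
\end{itemize}
\end{thm}

Theorem \ref{thm:2} follows, since (a) is impossible at a branch point. Theorem \ref{thm:1} follows too: the dichotomy shows that the interior of $Z$ is closed in the connected manifold $\M$.

In the proof we may assume that \emph{$n$ is even}. Otherwise we add a tangential variable on which nothing depends. The conclusions for $Z\times\R$ imply those for $Z$ by slicing.

We call $G$ \emph{$\e$-flat} if it is real at real points, holomorphic in the complex region $\{|x|,|z|,|p|<1/\e\}$, and bounded by $\e$ there.

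\begin{lem}[Rescaling]\label{lem:rescale}
Let $u$ be in normal form and let $\e>0$. There are $\kappa,r_0\in(0,1)$ such that for $x\in B'_{r_0}$ and $\delta\leq r_0$ the map $\hat u=(u(x+\delta\,\cdot)-u(x))/(\kappa\delta)$ solves an $\e$-flat system in $B_1^+$ with source $\hat\sigma=\sigma(x+\delta\,\cdot)/\kappa$, and
\begin{align}\label{eq:small}
\|\hat u\|_{C^{1,2\alpha}(B_1^+)}+\|\hat\sigma\|_{C^{0,2\alpha}(B_1')}\leq\e.
\end{align}
\end{lem}

\begin{proof}
The new nonlinearity is $\kappa^{-1}(G_1,\delta G_0)(x+\delta\xi,u(x)+\kappa\delta z,\kappa p)$. By \eqref{N} we have $|G_1(x,z,p)|\leq C(|x|+|z|+|p|^2)$ and $\sigma(0)=0$. It suffices to choose first $\kappa\ll\e^3$ and then $r_0$.
\end{proof}

\section{Analytic Estimates}\label{sec:analytic}
In this section we collect three tools for $\e$-flat systems. Constants depend only on $n,m,\alpha$ unless we say otherwise. We write $[v]_k$ for the homogeneous Taylor polynomial of degree $k$ of $v$ at $0$, and $|[v]_k|$ for its supremum on the unit half-ball (or on $B_1'$, if $v$ is a trace). We also set $\|v\|_t:=\|v(t\,\cdot)\|_{C^{1,\alpha}(B_1^+)}$.

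\subsection{Complex deformations}
Let $\psi\in C_c^\infty([0,1))$ be constant near $0$. Let $J$ be a real antisymmetric matrix with $Je_{n+1}=0$ and $|J|\leq1$. We define
\begin{align*}
\Phi_{s,\theta}(x):=e^{\psi(|x|)(sI+\theta J)}x.
\end{align*}
Let $\mathcal K\subset\C^2$ be a bounded, convex, open neighborhood of $0$. We assume that for all $(s,\theta)\in\mathcal K$ and all $r$, either
\begin{align*}
\text{(a) }J=0\text{ and }r\psi'(r)\Ree s\geq-1/2,\qquad\text{or}\qquad\text{(b) }|r\psi'(r)|(|s|+|\theta|)\leq c_n,
\end{align*}
where $c_n>0$ is small. Finally, let $S\subset\overline{B_1^+}$ be a closed half-ball or half-annulus centered at $0$ which is a relative neighborhood of the support $S_\psi$ of $\psi(|\cdot|)$.

\begin{lem}[Deformation]\label{lem:deform}
Given these data and $M>0$, there are $\e,C>0$ with the following property. Let $u$ solve an $\e$-flat system $G$ without source in $S$, with $\|u\|_{C^{1,\alpha}(S)}\leq M$. Then the map $(s,\theta)\mapsto u\circ\Phi_{s,\theta}$, defined for small real parameters, extends to a holomorphic map $\mathcal K\to C^0(S_\psi)$ which is bounded by $C$. For two such pairs $(u,G)$ and $(\tilde u,\tilde G)$, the extensions differ by at most $C(\|u-\tilde u\|_{C^{1,\alpha}(S)}+\sup|G-\tilde G|)$.
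\end{lem}

\begin{proof}
\emph{Step 1: The deformed Laplacian.} Put $X=sI+\theta J$, $r=|x|$, $\hat x=x/r$, $\mu=1+sr\psi'$ and $B=I+r\psi'X\hat x\otimes\hat x$. Then $D\Phi=e^{\psi X}B$ and
\begin{align*}
A:=\det D\Phi\,(D\Phi)^{-1}(D\Phi)^{-T}=e^{(n-1)s\psi}\mu B^{-1}B^{-T}.
\end{align*}
The matrix $\mu B^{-1}B^{-T}$ has positive definite real part for parameters in $\overline{\mathcal K}$. In case (a) it equals $\mu^{-1}\hat x\otimes\hat x+\mu(I-\hat x\otimes\hat x)$ with $\Ree\mu\geq1/2$, and in case (b) it is close to $I$. Hence $P=-\operatorname{div}(A\nabla\,\cdot):H_0^1(B_1)\to H^{-1}(B_1)$ is Fredholm of index zero.

We claim that $P$ is injective. In polar coordinates, $-P/\det D\Phi$ equals
\begin{align*}
\mathsf d^2+n\tilde r^{-1}\mathsf d+\tilde r^{-2}\Delta_{S^n},\qquad\tilde r=re^{s\psi},\qquad\mathsf d=(\p_r\tilde r)^{-1}(\p_r-\theta\psi'\,Jx\cdot\nabla).
\end{align*}
For small real parameters this is the chain rule, and in general it follows by analyticity. Expand an element of the kernel in spherical harmonics of degree $l$ which are eigenfunctions of $Jx\cdot\nabla$, with eigenvalue $i\nu$. Each coefficient solves a second order ODE and is bounded at $0$. It is therefore a multiple of $\tilde r^le^{i\nu\theta\psi}$. This function equals $1$ at $r=1$, which proves the claim.

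The operator $P$ commutes with the reflection in $y$. So the Dirichlet and the conormal problem on $B_1^+$, with zero data on $\p B_1$, are uniquely solvable. By Schauder theory, $P^{-1}$ maps functionals $\va\mapsto\int g_1:\nabla\va+g_0\cdot\va$, where $g_0,g_1\in C^{0,\alpha}$ are supported in a fixed smaller ball, to $C^{1,\alpha}(B_1^+)$. It is bounded and holomorphic on $\mathcal K$.

\emph{Step 2: The nonlinear problem.} We cut off $u$ away from $S_\psi$, and fix a radial function $\zeta\in C_c^\infty(B_1)$ which equals $1$ near $S_\psi$. Define
\begin{align*}
\mathcal E_{s,\theta}(v)(\va):=\int_{B_1^+}\nabla v\,A:\nabla\va+\zeta\det D\Phi\,\big(G_1:\nabla\va\,(D\Phi)^{-1}+G_0\cdot\va\big)dx,
\end{align*}
where $G$ is evaluated at $(\Phi,v,\nabla v\,(D\Phi)^{-1})$. For small real parameters,
\begin{align*}
\mathcal E_{s,\theta}(u\circ\Phi)(\va)=\mathcal E_{0,0}(u)(\va\circ\Phi^{-1})=\mathcal E_{0,0}(u)(\va).
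\end{align*}
The last equality holds because $\va\circ\Phi^{-1}-\va$ is supported in $S_\psi$, where $u$ is a solution. By Step 1, for small $\e$ the equation $\mathcal E_{s,\theta}(v)=\mathcal E_{0,0}(u)$ is the fixed point equation of a contraction on a large ball of $C^{1,\alpha}(B_1^+;\C^m)$. This contraction is holomorphic in $(s,\theta,v)$ and Lipschitz in $(u,G)$. Its fixed point is the desired extension.
\end{proof}

The first consequence is a bound on Taylor coefficients with an almost sharp radius.

\begin{cor}\label{cor:taylor}
For $\eta\in(0,1]$ there are $\e,C_\eta>0$ with the following property. Let $t\leq1$, and let $u,\tilde u$ solve the same $\e$-flat system without source in $B_t^+$, with $C^{1,\alpha}(B_t^+)$ norms at most $1$. Let $v,\tilde v$ solve the systems linearized at $u,\tilde u$, without source. Then these four maps are the sums of their Taylor series in $B^+_{e^{-\eta}t}$. With $Q_k=C_\eta(e^\eta/t)^k$ we have
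\begin{gather*}
|[u]_k|\leq Q_k,\qquad|[u-\tilde u]_k|\leq Q_k\|u-\tilde u\|_t,\qquad|[v]_k|\leq Q_k\|v\|_t,\\
|[v-\tilde v]_k|\leq Q_k\big(\|v-\tilde v\|_t+\|u-\tilde u\|_{C^{1,\alpha}(B_t^+)}\|v\|_t\big).
\end{gather*}
\end{cor}

\begin{proof}
First let $t=1$. Take $J=0$ and $\psi=1$ on $[0,e^{-\eta}]$. Condition (a) holds for $|\Ree s|<\gamma$ and $|\Imm s|<4$, if $\gamma=\gamma(\eta)$ is small. Fix $x\in B^+_{e^{-\eta}}$ and evaluate the extension from Lemma \ref{lem:deform} at the points $e^\tau x$, $\tau\leq0$. This extends $s\mapsto u(e^sx)$ to a holomorphic function, bounded by $C_\eta$, on $\{\Ree s<\gamma,\ |\Imm s|<4\}$.

By Schauder theory $u$ is smooth up to $B_1'$, and hence analytic near $0$ \cite[Section 6.8]{Mo66}. So the extension is $2\pi i$-periodic for $\Ree s\ll0$, and thus everywhere. It follows that $\xi\mapsto u(\xi x)$ is holomorphic and bounded by $C_\eta$ in the unit disc. Cauchy's estimate bounds $[u]_k$, and the Lipschitz dependence in Lemma \ref{lem:deform} bounds $[u-\tilde u]_k$.

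For the remaining claims we normalize $\max\{\|v\|_1,\|\tilde v\|_1\}=1$. We then apply the same argument to the pairs $(u,v)$ and $(\tilde u,\tilde v)$, which solve a $C\e$-flat system with $2m$ components.

For $t<1$ we pass to $(u(t\,\cdot)-u(0))/t$ and $v(t\,\cdot)$. The rescaled systems are $2\e$-flat, and those for $u$ and $\tilde u$ differ by at most $C|u(0)-\tilde u(0)|$.
\end{proof}

\subsection{Removing the source}\label{sec:remove}
Let $u$ solve an $\e$-flat system in $B_1^+$ with source $\sigma\geq0$, and assume that $u,\sigma$ satisfy \eqref{eq:small} with $\e$ small. Fix $\eta\in(0,1/2]$. Let $\chi$ be a smooth nonincreasing function with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[e^\eta,\infty)$, and put $\chi_t=\chi(|x'|/t)$. Let $\rho\in(0,1/4)$, and suppose that
\begin{align*}
b:=\sup_{t\in[\rho,1/4]}\|\chi_t\sigma\|_{C^{0,\alpha}(B_1')}
\end{align*}
is small. Fix $\zeta\in C_c^\infty(B_1)$ with $\zeta=1$ on $B_{3/4}$. By the contraction principle in $C^{1,\alpha}(B_1^+)$, for $t\in[\rho,1/4]$ there is a unique small admissible map $w_t$ which vanishes on $\p B_1$ and satisfies
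\begin{align}\label{eq:wt}
\int_{B_1^+}\nabla w_t:\nabla\va\,dx+\langle\zeta(G[u]-G[u-w_t]),\va\rangle=\int_{B_1'}\chi_t\sigma\va^1dx'.
\end{align}
The map $u_t:=u-w_t$ solves the system in $B^+_{3/4}$ with source $(1-\chi_t)\sigma$. In particular it has no source in $B_t^+$. We denote the trace of $u_t^1$ by $f_t$. We have
\begin{align}\label{eq:ut}
\|u-u_t\|_{C^{1,\alpha}(B_1^+)}\leq C\|\chi_t\sigma\|_{C^{0,\alpha}(B_1')}\leq Cb.
\end{align}
Let $L_t$ be the linearization of the left hand side of \eqref{eq:wt} at $w_t$. By the implicit function theorem, $v_t:=-\p_tu_t$ exists and solves $L_tv_t=\nu_t$. Here the source
\begin{align*}
\nu_t:=\sigma\,\p_t\chi_t\geq0\qquad\text{is supported in }\{t\leq|x'|\leq e^\eta t\}.
\end{align*}
We compare $v_t$ with the solution $\bar v_t$ of $L_{1/4}\bar v_t=\nu_t$. All these linear problems carry zero data on $\p B_1$.

\begin{lem}\label{lem:remove}
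For $t\in[\rho,1/4]$ we have
\begin{gather}
\sup_{B_t^+}|u-u_t|\leq Ct\sup_{B'_{2t}}\sigma,\qquad\|v_t\|_{t/2}\leq Ct^{1-n}\|\nu_t\|_{L^1},\label{eq:rem1}\\
b\,\|v_t\|_{e^{-\eta}t}+\|v_t-\bar v_t\|_{e^{-\eta}t}\leq C_\eta b\,t^{1-n}\|\nu_t\|_{L^1}.\label{eq:rem2}
\end{gather}
\end{lem}

\begin{proof}
We use the weak Lebesgue norm $\|v\|_*:=\|\nabla v\|_{L^{(n+1)/n,\infty}(B_1^+)}$. It controls the norm of $v$ in $L^{(n+1)/(n-1),\infty}$. Hence the average of $|v|$ over $B_r^+(x)$, $x\in B_1'$, is at most $Cr^{1-n}\|v\|_*$.

Consider the Laplacian with our boundary conditions. By the Calder\'on--Zygmund estimate, interpolation and the gradient bound for the Green function, the norm $\|\cdot\|_*$ of a solution is controlled by the $L^{(n+1)/n,\infty}$ norm of divergence data and the mass of measure data. By a Neumann series the same holds for linear systems whose coefficients differ from those of the Laplacian by $O(\e)$ in $L^\infty$. This applies to $L_t$, and to \eqref{eq:wt} viewed as a linear system for $w_t$. By \eqref{eq:ut} the coefficients of $L_t$ and $L_{1/4}$ differ by $O(b)$ in $C^{0,\alpha}$. Thus
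\begin{gather*}
\|w_t\|_*\leq C\|\chi_t\sigma\|_{L^1},\qquad\|v_t\|_*+\|\bar v_t\|_*\leq C\|\nu_t\|_{L^1},\\
\|v_t-\bar v_t\|_*\leq Cb\|\nu_t\|_{L^1}.
\end{gather*}
The bound for $w_t$ follows from the local $W^{1,p}$ estimate, $p>n+1$, in $B_{2t}^+$. The other bounds follow from Schauder estimates in $B_t^+$, where $\nu_t=0$.
\end{proof}

\subsection{Positivity of the Green function}
Let $V_z$ be the solution of $L_{1/4}V_z=\delta_z$ given by the Neumann series above, so that $\bar v_t=\int V_z\,\nu_t(z)dz$. We denote by $\A_k(v)$ the average of $[v^1]_k$ over the unit sphere $S^{n-1}\subset\R^n\times\{0\}$.

\begin{lem}[Positivity]\label{lem:pos}
There are $c,t_0>0$ such that, if $\e$ is small, then
\begin{align*}
\A_k(V_z)\geq c\,k^{-1}|z|^{1-n-k}\qquad\text{for all }z\in B'_{2t_0}\setminus\{0\}\text{ and all even }k\geq2.
\end{align*}
\end{lem}

\begin{proof}
\emph{Step 1: Continuation around the pole.} By Corollary \ref{cor:taylor} with $\eta=1$ and Bernstein's inequality for polynomials, $u_{1/4}$ extends to a fixed complex ball around $0$, with a uniform bound. So the coefficients of $L_{1/4}$ are holomorphic there and differ by $O(\e)$ from those of the Laplacian.

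Let $\gamma_n|x|^{1-n}$ be the Neumann function of the half-space. By the estimates in the proof of Lemma \ref{lem:remove},
\begin{align*}
\delta^{n-1}V_z(z+\delta x)=\gamma_n|x|^{1-n}e_1+O(\e+\delta)
\end{align*}
in $C^{1,\alpha}$ on any fixed half-annulus, for small $z$ and $\delta$.

Put $e=z/|z|$, and let $\vartheta\in S^{n-1}$ be orthogonal to $e$. Let $J$ generate the rotations of the plane spanned by $e$ and $\vartheta$. Fix a large absolute constant $M$. We choose $\psi$ supported in $(0,1)$, equal to $1$ at some radius, and so slowly varying in $\log r$ that (b) holds on $\{|s|,|\theta|<2M\}$. For every small $\delta$ we apply Lemma \ref{lem:deform} to $\delta^{n-1}V_z(z+\delta\,\cdot)$ and to the harmonic map $\gamma_n|x|^{1-n}e_1$. The extensions for different $\delta$ patch together, since they agree at real parameters. If $\e$ and $t_0$ are small, we find that $V_z^1(z-e^{s}e^{\theta J}z)$ extends holomorphically to $\{\Ree s<M,\ |\Imm s|<M,\ |\theta|<M\}$. There it equals $\gamma_n|z|^{1-n}e^{(1-n)s}(1+O(\e+|z|))$.

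We write points of the plane as $|z|(\xi_1e+\xi_2\vartheta)$ and put $\xi_\pm=\xi_1\pm i\xi_2$, so that $1-\xi_\pm=e^{s\pm i\theta}$. In these coordinates $\mathcal V:=\gamma_n^{-1}|z|^{n-1}V_z^1$ satisfies
\begin{align}\label{eq:V}
\mathcal V=\mathcal V_0\,(1+O(\e+|z|)),\qquad\mathcal V_0:=(1-\xi_+)^{\frac{1-n}2}(1-\xi_-)^{\frac{1-n}2}.
\end{align}
It is holomorphic, and \eqref{eq:V} holds, in the region where $\xi_\pm\notin[1,\infty)$, $|\xi_\pm|<2e^\pi$, and the ratio of $|1-\xi_+|$ and $|1-\xi_-|$ is bounded above and below by a given absolute constant. The choice of $M$ depends on this constant.

\emph{Step 2: A contour integral.} Let $2l=k+n-2$. We integrate over $S^{n-1}$ in polar coordinates around $e$, in which the density is $\xi_2^{n-2}$. Since $n$ is even, we obtain
\begin{align*}
\A_k(V_z)=c_n'|z|^{1-n-k}\int\Big(\text{coefficient of }(\xi_+\xi_-)^l\text{ in }\xi_2^{n-2}\mathcal V\Big)d\vartheta
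\end{align*}
with a constant $c_n'>0$. The coefficient is the integral of the closed form
\begin{align*}
(2\pi i)^{-2}\xi_2^{n-2}\,\mathcal V\,(\xi_+\xi_-)^{-l-1}d\xi_+\wedge d\xi_-
\end{align*}
over the torus
\begin{align*}
\xi_\pm=\exp\big(ia_\pm+|a_\pm|-\tfrac12|a_\mp|-h\big),\qquad a_\pm\in[-\pi,\pi],
\end{align*}
for large $h$. For every $h>0$ we have $\xi_\pm\notin[1,\infty)$ on this torus. Moreover, both $|1-\xi_+|$ and $|1-\xi_-|$ are comparable to $\min\{1,|a_+|+|a_-|+h\}$. Hence we may lower $h$ to $1/l$.

With $\varrho=|a_+|+|a_-|+1/l$ we then have $|\xi_2|\leq C\varrho$, $|\mathcal V_0|\leq C\varrho^{1-n}$ and $|\xi_+\xi_-|^{-l}\leq Ce^{-l\varrho/2}$. By \eqref{eq:V}, replacing $\mathcal V$ by $\mathcal V_0$ changes the coefficient by at most
\begin{align*}
C(\e+|z|)\iint\varrho^{-1}e^{-l\varrho/2}da_+da_-\leq C(\e+|z|)/k.
\end{align*}
Finally, the average of $|s\omega-e|^{1-n}$ over $\omega\in S^{n-1}$ is ${}_2F_1(\frac{n-1}2,\frac12;\frac n2;s^2)$. Its coefficient of $s^k$ is positive and comparable to $1/k$. This term dominates the error if $\e$ and $t_0$ are small.
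\end{proof}

\section{Finite Order of Contact}\label{sec:finite}
In this section $u$ is a solution in normal form, and $q:=|\nabla'f|+\sigma$. We first prove a propagation of smallness estimate. Its important feature is that $r_1$ does not depend on $\Lambda$.

\begin{prop}\label{prop:prop}
There is $r_1=r_1(n,m,\alpha)\in(0,1/8)$ such that for each $\Lambda\geq1$ there are $r_0,k_0>0$ with the following property. Let $x\in B'_{r_0}$, $0<\delta\leq r_0$, $0<\rho\leq r_1$ and $k\geq k_0$. If
\begin{align*}
q\leq e^{-k/\Lambda}\ \text{ in }B'_\delta(x)\qquad\text{and}\qquad q\leq\rho^{3k}\ \text{ in }B'_{2\rho\delta}(x),
\end{align*}
then $q\leq e^{-k}$ in $B'_{r_1\delta}(x)$.
\end{prop}

\begin{proof}
Let $\eta=1/(40\Lambda)$, and let $\e$ be small depending on $\eta$. We rescale by Lemma \ref{lem:rescale}, drop the hats, and replace $k$ by the next even integer. If $k_0$ is large, then $f(0)=0$ and
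\begin{align*}
q\leq e^{-k/(2\Lambda)}\ \text{ in }B_1',\qquad q\leq\rho^{2k}\ \text{ in }B'_{2\rho}.
\end{align*}
By interpolation $\|\sigma\|_{C^{0,\alpha}}\leq Ce^{-k/(4\Lambda)}$. Also $\rho^{-\alpha}\sigma(0)\leq\sigma(0)^{1/2}$. Hence the construction of Section \ref{sec:remove} applies, with
\begin{align*}
b\leq C_\eta e^{-k/(4\Lambda)}=C_\eta e^{-10\eta k}.
\end{align*}
Below, constants denoted by $C$ are independent of $\eta$ and $\Lambda$.

\emph{Step 1: Each annulus contributes with a sign.} Let $t\in[\rho,t_0]$. We apply Lemma \ref{lem:pos} to $\bar v_t$. To $v_t-\bar v_t$ we apply Corollary \ref{cor:taylor} in $B^+_{e^{-\eta}t}$, together with \eqref{eq:ut} and \eqref{eq:rem2}. For large $k_0$ this gives
\begin{align*}
\A_k(v_t)\geq\big(ck^{-1}e^{-\eta(k+n)}-C_\eta b\,e^{2\eta k}\big)t^{1-n-k}\|\nu_t\|_{L^1}\geq2^{-k}t^{1-n-k}\|\nu_t\|_{L^1}.
\end{align*}

\emph{Step 2: A moment bound.} By \eqref{eq:rem1} we have $|f_\rho|\leq C\rho^{2k}$ in $B_\rho'$. By Corollary \ref{cor:taylor} with $\eta=1$, for each $\omega\in S^{n-1}$ the function $s\mapsto f_\rho(s\omega)$ is holomorphic and bounded by $C$ for $|s|<\rho/4$. By the two constants theorem it is bounded by $C\rho^k$ for $|s|\leq c\rho$. Therefore
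\begin{align}\label{eq:inner}
|[f_\rho]_j|\leq C^{j+1}\rho^{k-j}\qquad\text{for all }j\geq0.
\end{align}
In particular $|\A_k(u_\rho)|\leq C^k$. Corollary \ref{cor:taylor} also gives $|\A_k(u_{t_0})|\leq C^k$. Since $u_\rho-u_{t_0}=\int_\rho^{t_0}v_t\,dt$, Step 1 yields
\begin{align}\label{eq:moment}
\int_\rho^{t_0}t^{1-n-k}\|\nu_t\|_{L^1}dt\leq C^k.
\end{align}

\emph{Step 3: Conclusion.} Let $t\in[r_1,t_0/2]$ be a radius which we fix below. By \eqref{eq:moment},
\begin{align*}
\int_{B'_{2t}}\sigma\,dx'\leq\int\chi_\rho\sigma\,dx'+\int_\rho^{2t}\|\nu_s\|_{L^1}ds\leq(Ct)^k.
\end{align*}
As $\sigma$ is H\"older continuous, this gives $\sigma\leq(Ct)^{\theta k}$ in $B'_{2t}$, for some $\theta=\theta(n,\alpha)\in(0,1)$. By \eqref{eq:rem1} the same bound holds for $|f-f_t|$ in $B_t'$.

For $j\leq k$ we combine \eqref{eq:inner}, \eqref{eq:rem1}, \eqref{eq:moment} and Corollary \ref{cor:taylor} with $\eta=1$:
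\begin{align*}
|[f_t]_j|\leq|[f_\rho]_j|+\int_\rho^tC^{j+1}s^{1-n-j}\|\nu_s\|_{L^1}ds\leq C^kt^{k-j}.
\end{align*}
For $j>k$ we use $|[f_t]_j|\leq(C/t)^j$. Summing the Taylor series, we obtain for $r_1\ll t$ that
\begin{align*}
|f|+\sigma\leq(Ct)^{\theta k}+(Cr_1/t)^k\qquad\text{in }B'_{r_1}.
\end{align*}
Given $A>0$, we choose first $t$ and then $r_1$ so that the right hand side is at most $e^{-Ak}$. For $A=A(\alpha)$ large, interpolation with \eqref{eq:small} gives $q\leq C(r_1)e^{-2k}\leq e^{-k}$ in $B'_{r_1}$. Since $\kappa\leq1$, this bound persists when we undo the rescaling.
\end{proof}

\begin{prop}[Unique continuation]\label{prop:ucp}
If $f+\sigma$ vanishes to infinite order at $0$, then $f=\sigma=0$ near $0$.
\end{prop}

\begin{proof}
By interpolation, $q$ vanishes to infinite order at $0$. Let $g:=-\log q$, with values in $(-\infty,\infty]$, and let $K(r):=\inf_{B_r'}g$. Suppose for a contradiction that $K(r)<\infty$ for all $r>0$.

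\emph{Step 1: Fast decay.} Let $\Lambda\geq1$, and let $r$ be small depending on $\Lambda$. We apply Proposition \ref{prop:prop} with $x=0$, $\delta=r$ and $k=\Lambda K(r)$. Its second hypothesis holds if $\rho$ is small enough. Thus $K(r_1r)\geq\Lambda K(r)$. As $\Lambda$ is arbitrary,
\begin{align}\label{eq:fast}
|x|^\beta g(x)\to\infty\quad\text{as }x\to0,\qquad\text{for every }\beta>0.
\end{align}

\emph{Step 2: A barrier.} Let $\rho=r_1/8$, choose $A$ with $e^{r_1A/4}\geq6\log(1/\rho)$, and put $\Lambda=2e^A$. Let $r_0,k_0$ correspond to this $\Lambda$. Fix $R\leq r_0$ with $g\geq k_0$ on $\overline{B_R'}$.

Let $\beta\geq2A$. By \eqref{eq:fast}, the function $|x|^\beta g(x)$ attains a finite minimum over $0<|x|\leq R$, at a point $x_*$. We claim that $|x_*|>R/2$. If not, put $\delta=A|x_*|/\beta$ and $x=x_*-\frac{r_1\delta}2\frac{x_*}{|x_*|}$. In $B'_\delta(x)$ we have $|z|\leq(1+A/\beta)|x_*|\leq R$. In $B'_{2\rho\delta}(x)$ we have $|z|\leq(1-r_1A/(4\beta))|x_*|$. By minimality,
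\begin{align*}
g\geq e^{-A}g(x_*)\ \text{ in }B'_\delta(x),\qquad g\geq e^{r_1A/4}g(x_*)\ \text{ in }B'_{2\rho\delta}(x).
\end{align*}
So Proposition \ref{prop:prop} applies with $k=2g(x_*)$. Since $x_*\in B'_{r_1\delta}(x)$, it gives $g(x_*)\geq2g(x_*)$. This is absurd, and the claim follows.

Consequently $g(x)\geq k_0(R/(2|x|))^\beta$ in $B_R'$ for all $\beta\geq2A$. Letting $\beta\to\infty$, we find $q=0$ in $B'_{R/2}$, which is a contradiction.
\end{proof}

\section{Free Boundary Structure}\label{sec:structure}
In this section we complete the proof of Theorem \ref{thm:3}. By Proposition \ref{prop:ucp} we may assume that $f+\sigma$ has finite order at $0$.

After one fixed rescaling as in Lemma \ref{lem:rescale}, the solutions $u_x$, for $x\in Z$ near $0$, satisfy \eqref{N} and the assumptions of Section \ref{sec:remove} with $\eta=1/2$. Here we use that $\sigma_x(0)=0$, so that $\|\chi_t\sigma_x\|_{C^{0,\alpha}}\leq C\e t^\alpha$. We change coordinates linearly on $\R^n$ and multiply $f$ by a constant. Then (P) still holds, and $|T_x-I|\leq1/10$ near $0$. From now on the scales $r,R$ are dyadic, and constants may depend on $(f,\sigma)$.

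\subsection{An almost monotone frequency}
A \emph{Signorini solution} is a harmonic function $v$ on a half-ball with $v\geq0$, $\p_yv\leq0$ and $v\p_yv=0$ on the flat part. We use three known facts.
\begin{itemize}
\item Signorini solutions satisfy local $C^{1,1/2}$ estimates \cite{AC04}. If the zero obstacle is replaced by a $C^{1,\alpha}$ obstacle with $\alpha<1/2$, they satisfy local $C^{1,\alpha}$ estimates \cite[Theorem 1]{RS17}.
\item Let $\xi\in\R^n$, and let $H_v(\xi,s)^2$ be the average of $v^2$ over the half-sphere of radius $s$ around $\xi$. The frequency $I_v(\xi,s):=s\p_s\log H_v$ is nondecreasing. More precisely, $sH_v^2\,\p_sI_v$ is twice the average of $((X-\xi)\cdot\nabla v(X)-I_vv(X))^2$ over that half-sphere \cite{ACS08}.
\item If a harmonic function is bounded by $1$ in $B_6^+$ and its Cauchy data on $B_6'$ are bounded by $\delta$, then its $L^2(B_3^+)$ norm is at most $C\delta^\theta$, with $\theta=\theta(n)>0$ \cite{ARRV09}.
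\end{itemize}

Put $E_x(r):=\sup_{B_r'}(f_x+r\sigma_x)$. Choose $N_0\in\mathbb N$ with $\limsup_{r\to0}r^{-N_0}E_0(r)=\infty$, and let $N=N_0+4$. We define
\begin{align*}
M_x(r):=r^N+\sum_{r\leq R\leq1}(r/R)^NE_x(R),
\end{align*}
so that $M_x(r)=2^{-N}M_x(2r)+E_x(r)$.

\begin{lem}[Approximation]\label{lem:approx}
There are $\gamma,C>0$ such that for $x\in Z$ near $0$ and small $r$ there is a Signorini solution $v_{x,r}$ in $B_{10}^+$ with the following properties.
\begin{itemize}
\item[(i)] We have $\|v_{x,r}\|_{C^{1,1/2}(B_{10}^+)}\leq CM_x(r)$, and on $B'_{10}$
\begin{align*}
|v_{x,r}-f_x(r\,\cdot)|+|\p_yv_{x,r}+r\sigma_x(r\,\cdot)|\leq Cr^\gamma M_x(r).
\end{align*}
\item[(ii)] Let $z\in Z\cap B_r'(x)$, $r'\in\{r,r/2\}$ and $\bar z=T_x^{-1}(z-x)/r$. Then $M_z(r')$ is comparable to $M_x(r)$, and
\begin{align*}
\big\|v_{z,r'}-v_{x,r}\big(\bar z+\tfrac{r'}r\,\cdot\big)\big\|_{C^1(B_2^+)}\leq Cr^\gamma M_x(r).
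\end{align*}
\end{itemize}
\end{lem}

\begin{proof}
We drop the index $x$. Let $t=Ar$ with a large dyadic constant $A$. Then $M(t)\leq A^NM(r)$.

\emph{Step 1: The analytic part.} By \eqref{eq:rem1} and Schauder estimates, $\|u_R-u_{2R}\|_{R/2}\leq CE(4R)$ for $R\leq1/8$. We write $f_t=f_{1/4}+\sum_{t\leq R\leq1/8}(f_R-f_{2R})$. For $k\geq N$, Corollary \ref{cor:taylor} gives
\begin{align*}
|[f_t]_k|\leq C^k\Big(1+\sum_{t\leq R\leq1/8}R^{-k}E(4R)\Big)\leq C^{k+1}t^{-k}M(t).
\end{align*}
By \eqref{eq:rem1} we also have $|f_t|\leq CM(t)$ in $B_t'$. Hence the Taylor polynomial of $f_t$ of degree $N-1$ is bounded by $CM(t)$ in $B'_{ct}$, and the coefficient bound extends to $k<N$. Therefore $f_t$ has an even harmonic extension $h$ to $B_{ct}$, for a smaller $c$, with $|h|\leq CM(t)$.

\emph{Step 2: The remainder.} The map $w_t=u-u_t$ is bounded by $CM(t)$ in $B_t^+$. It solves a linear system with source $\sigma$ there. By \eqref{N} and \eqref{eq:ut}, after rescaling $B_t^+$ to $B_1^+$ the coefficients of this system differ from those of the Laplacian by $O(t^\alpha)$ in $C^{0,\alpha}$.

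The function $\tilde w:=w_t^1+h$ has trace $f$. We rescale, and divide by $M(t)$. Then $\tilde w$ solves the Signorini problem in $B_c^+$ with a right hand side $\operatorname{div}g_1+g_0$, where $\|(g_0,g_1)\|_{C^{0,\alpha}}\leq Ct^\alpha\|w_t\|_{C^{1,\alpha}}$ on every smaller ball. Subtracting a solution of the Neumann problem turns this right hand side into a $C^{1,\alpha}$ obstacle. We apply \cite[Theorem 1]{RS17} to $\tilde w$ and linear Schauder estimates to the other components of $w_t$, and absorb the terms with the factor $t^\alpha$. This yields $\|w_t\|_{C^{1,\alpha}(B^+_{c/2})}\leq C$.

Let $v$ be the Signorini solution in $B^+_{c/2}$ with the boundary values of $\tilde w$ on the sphere. Testing each variational inequality with the other solution gives $\|\tilde w-v\|_{H^1}\leq Ct^\alpha$. By interpolation, $\|\tilde w-v\|_{C^1(B^+_{c/4})}\leq Ct^\gamma$. Since the rescaled source equals $-\p_y\tilde w+O(t^\alpha)$, we obtain (i) for $A\geq40/c$.

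\emph{Step 3: Consistency.} The comparability in (ii) follows from inclusions of balls. By (i), and since $|T_z-T_x|+|c_z-c_x|\leq Cr^\alpha$, the Cauchy data of the two functions in (ii) differ by $O(r^\gamma M_x(r))$ on $B_6'$, after decreasing $\gamma$. Stability for the Cauchy problem and interpolation give (ii), again with a smaller $\gamma$.
\end{proof}

The estimates in (i) persist under small changes of $x$, up to a factor $2$. So we may choose $x\mapsto v_{x,r}$ to be a Borel map. We set $H(x,r):=H_{v_{x,r}}(0,1)$ and $I(x,r):=I_{v_{x,r}}(0,1)$.

\begin{prop}\label{prop:freq}
There are a compact neighborhood $Z_0$ of $0$ in $Z$ and $r_0,C_1,C>0$ such that for $x\in Z_0$ and $r\leq r_0$
\begin{align*}
M_x(r)\leq C_1H(x,r),\qquad I(x,r)\leq N-1,\qquad I(x,r/2)\leq I(x,r)+Cr^\gamma.
\end{align*}
\end{prop}

\begin{proof}
\emph{Step 1: An initial scale.} There are $r_i\to0$ such that $M_0(R)\leq(R/r_i)^{N_0}M_0(r_i)$ for all $R\geq r_i$. Then $E_0(r_i)\geq M_0(r_i)/2$. Along a subsequence, the functions $v_{0,2^lr_i}(2^{-l}\,\cdot)/M_0(r_i)$ converge for each $l\geq0$. By Lemma \ref{lem:approx} the limits patch together to a nontrivial global Signorini solution which grows at most like $|X|^{N_0}$. Its frequency is at most $N_0$. So for large $i$ we have $I(0,r_i)\leq N_0+1$ and $M_0(r_i)\leq CH(0,r_i)$, with $C$ independent of $i$. By Lemma \ref{lem:approx} (ii), the same bounds hold with $N_0+2$ and a larger $C$ at all $x\in Z$ in a neighborhood of $0$ which depends on $i$.

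\emph{Step 2: Iteration.} Suppose that the first two inequalities hold at $(x,r)$. Then $H_{v_{x,r}}(0,1/2)\geq2^{1-N}H(x,r)$. If $r$ is small depending on $C_1$, Lemma \ref{lem:approx} gives
\begin{gather*}
H(x,r/2)\geq\tfrac32\,2^{-N}H(x,r),\qquad I(x,r/2)\leq I(x,r)+Cr^\gamma,\\
E_x(r/2)\leq C_0H(x,r).
\end{gather*}
Here $C_0$ comes from the $C^1$ estimate for $v_{x,r}$ and depends only on $n$. If $C_1\geq2^{N+1}C_0$, it follows that
\begin{align*}
M_x(r/2)\leq(2^{-N}C_1+C_0)H(x,r)\leq C_1H(x,r/2).
\end{align*}
We fix such a $C_1$ which also exceeds the constant in Step 1. Then we take $r_0=r_i$ so small that the errors $Cr^\gamma$ add up to less than $1$. The claim follows by induction.
\end{proof}

We define $\Theta(x,r):=I(x,r)+C_2r^\gamma$, with $C_2$ so large that
\begin{align}\label{eq:theta}
\Theta(x,r)-\Theta(x,r/2)\geq|I(x,r)-I(x,r/2)|+r^\gamma.
\end{align}
Thus $\Theta$ is nonnegative, bounded and nondecreasing in $r$. We also put $W(x,r):=\Theta(x,32r)-\Theta(x,16r)$.

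\subsection{Flatness and rigidity}
In the next two proofs we use the following consequence of Lemma \ref{lem:approx} and Proposition \ref{prop:freq}. Any sequence $v_{x,r}/H(x,r)$ with $x\in Z_0$ and $r\to0$ has a subsequence converging in $C^1$ to a nontrivial Signorini solution $v_\infty$, which satisfies $v_\infty(0)=|\nabla v_\infty(0)|=0$. Moreover, in the situation of Lemma \ref{lem:approx} (ii) with $x,z\in Z_0$, the frequency $I_{v_{x,r}}(\bar z,r'/r)$ equals $I(z,r')+O(r^\gamma)$.

\begin{lem}[Flatness]\label{lem:flat}
For $x\in Z_0$ and small $r$ there is $e\in S^{n-1}$ such that
\begin{align*}
|(z-z')\cdot e|^2\leq Cr^2\big(W(z,r)+W(z',r)\big)\qquad\text{for all }z,z'\in Z_0\cap B_r'(x).
\end{align*}
\end{lem}

\begin{proof}
Let $v=v_{x,32r}/H(x,32r)$ and $\bar z=T_x^{-1}(z-x)/(32r)\in B'_{1/16}$. The half-annulus with center $\bar z$ and radii $1/2$ and $1$ contains $D:=B_{3/4}^+\setminus B_{5/8}$. We integrate the formula for $\p_sI_v$ over $s\in[1/2,1]$ and use \eqref{eq:theta}. This gives
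\begin{align*}
\int_D\big((X-\bar z)\cdot\nabla v-I_v(\bar z,1)v\big)^2dX\leq CW(z,r).
\end{align*}
On $\R^n$ consider the quadratic form $Q(\xi):=\min_{c\in\R}\int_D(\xi\cdot\nabla v-cv)^2dX$. Subtracting the relations for $z$ and $z'$, we get $Q(\bar z-\bar z')\leq C(W(z,r)+W(z',r))$.

It remains to bound the largest eigenvalue of $Q$ from below for small $r$. If this failed, a limit $v_\infty$ would satisfy $\p_iv_\infty=c_iv_\infty$ for $i\leq n$ in $D$, and hence everywhere by analyticity. Then $v_\infty=e^{c\cdot x'}g(y)$ with $g''+|c|^2g=0$ and $g(0)=g'(0)=0$. This forces $v_\infty=0$, a contradiction.
\end{proof}

\begin{lem}[Rigidity]\label{lem:rigid}
Given $\rho,\eta'>0$ there is $\eta>0$ with the following property. Let $x\in Z_0$, $r\leq\eta$ and $\lambda\in\R$. Suppose that the set
\begin{align*}
\{z\in Z_0\cap B_r'(x):\ \lambda-\eta\leq\Theta(z,r/2)\leq\Theta(z,r)\leq\lambda\}
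\end{align*}
is not contained in the $\rho r$-neighborhood of an affine $(n-2)$-plane. Then $\Theta(x,r)\geq\lambda-\eta'$.
\end{lem}

\begin{proof}
Take a sequence of counterexamples with $\eta\to0$, along which $\lambda$ converges. In the limit we find $n$ affinely independent points $\bar z_i\in\R^n$ with $I_{v_\infty}(\bar z_i,1/2)=I_{v_\infty}(\bar z_i,1)=\lambda$. Hence $(X-\bar z_i)\cdot\nabla v_\infty=\lambda v_\infty$ in an open set, and so everywhere. It follows that $v_\infty$ is invariant along the hyperplane $\Pi\subset\R^n$ through these points, and homogeneous of degree $\lambda$ with respect to it.

If $0\notin\Pi$, then the Cauchy data of $v_\infty$ vanish on one side of $\Pi$, since they vanish at $0$. This is impossible. Thus $0\in\Pi$ and $I_{v_\infty}(0,1)=\lambda$, which is a contradiction.
\end{proof}

For a measure $\mu$ on $\R^n$ let
\begin{align*}
\beta_\mu^2(x,r):=\inf_\Pi r^{-n-1}\int_{B_r'(x)}\dist(z,\Pi)^2d\mu(z),
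\end{align*}
where $\Pi$ runs over all affine hyperplanes of $\R^n$. Suppose that $\mu$ is finite and supported in $Z_0$. Averaging the estimate of Lemma \ref{lem:flat} over $z'$ gives
\begin{align}\label{eq:beta}
\beta_\mu^2(x,r)\leq Cr^{1-n}\int_{B_r'(x)}W(z,r)\,d\mu(z)\qquad\text{for }x\in Z_0.
\end{align}
In the Appendix we deduce the following bound from \eqref{eq:beta} and Lemma \ref{lem:rigid}.

\begin{prop}\label{prop:cover}
For small $R$, all $\varrho\leq R$ and all $x$, the set $Z_0\cap B_R'(x)$ can be covered by $C(R/\varrho)^{n-1}$ balls of radius $\varrho$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Proposition \ref{prop:cover} is the Minkowski bound. It also shows that $\mu=\mathcal H^{n-1}|_{Z_0}$ satisfies $\mu(B_R'(x))\leq CR^{n-1}$. We sum \eqref{eq:beta} over small dyadic scales and use Fubini's theorem:
\begin{align*}
\int\sum_r\beta^2_\mu(x,r)\,d\mu(x)\leq C\int\sum_rW(z,r)\,d\mu(z)<\infty.
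\end{align*}
By a theorem of Azzam and Tolsa \cite[Theorem 1.1]{AT15}, a set of finite $\mathcal H^{n-1}$ measure on which $\int_0^1\beta_\mu^2(x,r)\frac{dr}r$ is finite almost everywhere is countably $(n-1)$-rectifiable. This proves (b).
\end{proof}

\begin{rmk}[The boundary obstacle problem]
Theorem \ref{thm:1} also holds if $\M$ is an analytic part of $\p\Omega$ and $D_pa$ is symmetric. Lipschitz solutions are then $C^{1,\beta}$ up to $\M$ by \cite[Theorem A]{Sp}. At points of $Z$ the vector $a$ is tangential, so the proof of Lemma \ref{lem:normal} gives property (P) with $m=1$.
\end{rmk}

\section{Appendix}
Here we prove Proposition \ref{prop:cover} by the scheme of \cite{NV17}. All balls are balls in $\R^n$. We use the discrete Reifenberg theorem (\cite[Theorem 3.4]{NV17}, \cite[Theorem 1.1]{Mi18}) in the following form. There are $\delta_n,C_n>0$ with this property. Let $z_i\in B_t(x)$ and $s_i\leq t$, let the balls $B_{s_i/5}(z_i)$ be disjoint, and put $\mu=\sum s_i^{n-1}\delta_{z_i}$. If
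\begin{align}\label{eq:reif}
\int_{B_r(x_1)}\int_0^r\beta_\mu^2(z,s)\frac{ds}s\,d\mu(z)\leq\delta_nr^{n-1}\qquad\text{whenever }B_r(x_1)\subset B_{2t}(x),
\end{align}
then $\mu(B_t(x))\leq C_nt^{n-1}$.

\begin{proof}[Proof of Proposition \ref{prop:cover}]
\emph{Step 1: Packing.} We claim that there are $\eta',C_3>0$ with the following property. Let $z_i\in Z_0\cap B_R(x)$ be finitely many points, and let $s_i\leq R$ be dyadic radii such that the balls $B_{s_i/5}(z_i)$ are disjoint. Suppose that $\Theta(z_i,R)-\Theta(z_i,2s_i)\leq\eta'$ whenever $s_i<R$. Then $\sum s_i^{n-1}\leq C_3R^{n-1}$.

It suffices to show, by induction on dyadic $t\leq R/128$, that
\begin{align*}
\sum\{s_i^{n-1}:\ z_i\in B,\ s_i\leq t\}\leq C_nt^{n-1}\qquad\text{for every ball }B\text{ of radius }t.
\end{align*}
This is trivial for $t<\min s_i$. Assume it for smaller radii, and let $\mu$ be the measure associated with the points in this sum. By the induction hypothesis and disjointness, for $s\leq8t$ the points with $s_i\leq10s$ in any ball of radius $s$ have mass at most $Cs^{n-1}$.

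Now $\beta_\mu(z_i,s)=0$ unless $B_s(z_i)$ contains a second point. In that case all points $z_j$ in this ball have $s_j\leq5s$. By \eqref{eq:beta} and Fubini's theorem, the left hand side of \eqref{eq:reif} is at most
\begin{align*}
C\sum_{z_j\in B_{3r}(x_1)}s_j^{n-1}\sum_{s_j/5\leq s\leq2r}W(z_j,s)\leq C\eta'r^{n-1},
\end{align*}
where $s$ is dyadic. The inner sum telescopes, since $16s\geq2s_j$ and $32s\leq R$. For small $\eta'$ this gives \eqref{eq:reif}, which closes the induction.

\emph{Step 2: A recursion.} Let $\rho$ be a small dyadic number to be fixed, and let $\eta$ be given by Lemma \ref{lem:rigid}. Fix a dyadic $\varrho$. For $x\in\R^n$, $\lambda\in\R$ and $\varrho\leq R\leq\min\{\eta,r_0\}$, consider
\begin{align*}
S=\{z\in Z_0\cap B_R(x):\ \Theta(z,R)\leq\lambda\}.
\end{align*}
Let $F(\lambda)$ be the supremum, over $x$ and $R$, of $(\varrho/R)^{n-1}$ times the number of balls of radius $\varrho$ needed to cover $S$. It is finite, and it vanishes for $\lambda<0$.

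For $z\in S$ and dyadic $s\in[\varrho,R]$, we call $B_s(z)$ \emph{bad} if the set
\begin{align*}
\{z'\in S\cap B_s(z):\ \Theta(z',s/2)\geq\lambda-\eta\}
\end{align*}
lies in the $\rho s$-neighborhood of an $(n-2)$-plane. Let $s(z)$ be the largest bad radius, or $\varrho$ if there is none. If $s(z)<R$, then $\Theta(z,2s(z))\geq\lambda-\eta'$ by Lemma \ref{lem:rigid}. By Vitali's lemma and Step 1, the set $S$ is covered by balls $B_{s_i}(z_i)$ with $s_i=s(z_i)$ and $\sum s_i^{n-1}\leq C_3R^{n-1}$.

If $\rho s_i<\varrho$, then $B_{s_i}(z_i)$ is covered by $C(\rho)$ balls of radius $\varrho$. Otherwise this ball is bad. Its points in $S$ with $\Theta(\cdot,s_i/2)\geq\lambda-\eta$ are covered by $C\rho^{2-n}$ balls of radius $\rho s_i$. Its other points in $S$ are covered by $C$ balls of radius $s_i/2$, and satisfy $\Theta(\cdot,s_i/2)<\lambda-\eta$. Therefore
\begin{align*}
F(\lambda)\leq C_3\big(C\rho F(\lambda)+CF(\lambda-\eta)+C(\rho)\big).
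\end{align*}
We fix $\rho$ with $C_3C\rho\leq1/2$ and obtain $F(\lambda)\leq CF(\lambda-\eta)+C$. Since $\Theta$ is bounded, finitely many iterations give a bound which is independent of $\varrho$.
\end{proof}

\end{document}
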